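\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\aut}{\mathfrak{aut}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\db}{\bar\partial}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
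\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pardeg}{pardeg}

\begin{document}

\title[Wild parabolic Higgs bundles]{Wild parabolic Higgs bundles and local
systems for a real group on a compact K\"ahler manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study parabolic $G$-Higgs bundles and parabolic $G$-local systems on a
compact K\"ahler manifold with a normal crossing divisor, where $G$ is a linear
real reductive group or a finite cover of one. The weights and residues are
arbitrary, and the poles may have any order and be ramified. We prove that an
adapted pluriharmonic metric exists exactly when the object is polystable and
its second parabolic Chern number vanishes, and we deduce a bijection between
good objects of the two kinds. This extends the theorem of Biquard,
Garc\'{\i}a-Prada and Mundet i Riera, which concerns simple poles on curves. For
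$\GL_r\C$ it removes the projectivity hypothesis from Mochizuki's wild
correspondence. The main device is to choose the K\"ahler form after the initial
metric, so that it absorbs the curvature of that metric.
\end{abstract}

\maketitle

\section{Introduction}

Narasimhan and Seshadri \cite{NS} described the irreducible unitary local
systems on a compact Riemann surface by stable holomorphic bundles. Through the
work of Hitchin \cite{Hi}, Donaldson \cite{Do87}, Corlette \cite{Co88} and
Simpson \cite{Si88,Si92}, their theorem grew into a correspondence between
reductive local systems and polystable Higgs bundles, whose natural setting is a
compact K\"ahler manifold.

When a divisor is removed, one must prescribe the poles of the Higgs field or
connection, and the growth of the metric. For $\GL_r\C$ on a curve, simple poles
were treated by Simpson \cite{Si90}, and higher order poles by Sabbah \cite{Sa}
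and by Biquard and Boalch \cite{BB}. In higher dimension Biquard \cite{Bi}
treated simple poles along a smooth divisor, and Jost and Zuo \cite{JZ}
constructed harmonic metrics on semisimple local systems. Mochizuki
\cite{Mo06,Mo09,Mo11,Mo21} obtained the complete correspondence for a normal
crossing divisor and good poles of any order. His manifold is projective, and
the proof uses hyperplane sections. Recently Jiang and Li \cite{JL} proved the
existence theorem on a compact K\"ahler manifold for Higgs sheaves with simple
poles.

Less is known for other groups. Biquard, Garc\'{\i}a-Prada and Mundet i Riera
\cite{BGM} proved the correspondence for a real reductive group and simple poles
on a curve, and left higher order poles as a problem. For connected complex
groups on curves, a parahoric version is due to Huang, Kydonakis, Sun and Zhao
\cite{HKSZ}, and Huang and Sun \cite{HS} allowed `very good' irregular types.

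Our purpose is to remove these restrictions together. We take a real reductive
group $G$, a compact K\"ahler manifold of any dimension, a simple normal
crossing divisor, and poles of any order, possibly ramified. We prove that a
parabolic $G$-Higgs bundle or $G$-local system has an adapted pluriharmonic
metric if and only if it is polystable and its second parabolic Chern number
vanishes (Theorem \ref{th:main}). This gives a bijection between good objects of
the two kinds (Theorem \ref{th:bijection}). To our knowledge, the results are
new for real groups already on curves, and for $\GL_r\C$ when the poles have
higher order and the manifold is not projective. We also show that, when the
Chern number vanishes, polystability can be tested in a faithful representation
(Corollary \ref{cor:linear}). This settles a point raised in \cite[\S5.2]{BGM}.

The main difficulty lies in the nilpotent parts of the residues. Their Jordan
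types may jump along the divisor, so the usual model metrics built from
$\mathfrak{sl}_2$-triples are not available. In \cite{Mo06,Mo21,JL} one perturbs
the weights and passes to a limit. We keep the weights fixed. We embed the
bundle locally in a larger one with an explicit metric, and obtain an initial
metric whose curvature is bounded on one side only. Such a curvature is
dominated by its trace, and the trace has a small potential. It can therefore be
added, after damping, to the K\"ahler form without changing any characteristic
number. We know little about the local geometry of the new form, but its
potential is a barrier for the maximum principle, and this is enough.

The paper is arranged as follows. Section \ref{s:parabolic} recalls parabolic
bundles and their degree. Section \ref{s:objects} defines the two kinds of
objects and their stability. In Section \ref{s:initial} we construct the initial
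metric and the K\"ahler form. Section \ref{s:HK} proves the Hitchin--Kobayashi
correspondence, and Section \ref{s:passage} the bijection. An appendix contains
two matrix inequalities.

Three limitations should be stated. We assume that $G$ has a representation with
finite kernel. We do not treat the non-zero stability parameters of \cite{BGM},
which do not lead to flat connections. Finally, our correspondence is between
isomorphism classes, and we do not study the topology of moduli spaces.

\section{Parabolic bundles}\label{s:parabolic}

\subsection{Notation near the divisor}
Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, let
$D=\sum D_i$ be a non-empty simple normal crossing divisor, and let
$X'=X\smallsetminus D$. We write $dd^c=\ii\partial\db$. Choose metrics on the
bundles $\cO(D_i)$ such that $t_i=-\log|1_{D_i}|^2\geq3$, and put
\[
\tau=\sum\log t_i,\qquad \omega_P=\omega-\epsilon_0\,dd^c\tau .
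\]
For small $\epsilon_0>0$ this is a K\"ahler form of Poincar\'e type, and
$\omega_P\geq(1-\frac1{4n})\omega$. The forms $d\tau$ and $dd^c\tau$ are bounded
for $\omega_P$. We call a quantity \textbf{slow} if it is $O(\tau^p)$ for some
$p$. Forms are measured with $\omega_P$ unless we say otherwise.

Fix a non-increasing smooth function $\chi$, equal to $1$ on $(-\infty,1]$ and
to $0$ on $[2,\infty)$. The cut-off functions $\chi_\nu=\chi(\tau/\nu)$ satisfy
\begin{equation}\label{eq:cutoff}
|d\chi_\nu|+|dd^c\chi_\nu|\leq C/\nu .
\end{equation}

Near a point of $D$ we use a small polydisc in which $D=\{z_1\cdots z_l=0\}$. We
put $\vartheta_j=dz_j/z_j$ for $j\leq l$ and $\vartheta_j=dz_j$ for $j>l$. In
local estimates we may take $t_i=-\log|z_i|^2$ and $\tau=1+\sum\log t_i$, and
replace $\omega_P$ by the product metric with $|\vartheta_i|=t_i$ for $i\leq l$.
A \emph{ramified cover} is an extraction of roots of $z_1,\dots,z_l$.

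\subsection{Definition of parabolic bundle}
Let $V$ be a holomorphic vector bundle of rank $r$ on $X'$. A \emph{weighted
frame} is a holomorphic frame $(v_m)$ on the complement of $D$ in a polydisc,
with weights $a(v_m)\in(-1,0]^l$. Its \emph{model metric} makes the frame
orthogonal, with $|v_m|=\prod|z_i|^{-a_i(v_m)}$. A \textbf{parabolic structure}
is an atlas of weighted frames along $D$ whose model metrics are mutually
bounded, locally on $X$. This is a filtered bundle in the sense of \cite{Mo21}.
The frames generate a locally free $\cO_X(*D)$-module $\cV$.

Let $\cE$ be the sheaf on $X$ of bounded holomorphic endomorphisms. In the
multivalued unitary frame $(z^{a(v_m)}v_m)$, its sections are those whose entries
have the form
\begin{equation}\label{eq:entries}
z^cf,\qquad c\in[0,1)^l,\quad f\text{ holomorphic}.
\end{equation}
Here $c$ is a difference of weights modulo $\mathbb Z^l$. Such functions have
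bounded derivatives for $\omega_P$. A holomorphic endomorphism of norm
$O(e^{C\tau^p})$ belongs to $\cE$.

We use the distance $d(h,he^s)=|s|=(\tr s^2)^{1/2}$ between Hermitian metrics. A
metric is \textbf{adapted} if its distance to the model metrics is slow. An
adapted metric determines the parabolic structure. We write $R(h)$ for the Chern
curvature. Gluing model metrics by a partition of unity on $X$ gives a
\emph{standard metric} $k$. By \eqref{eq:entries}, $R(k)$ is bounded, and the
Chern connection of $k$ differs from those of the models by bounded forms.

\subsection{Parabolic degree and second Chern number}
A parabolic line bundle has metrics $\ell$ which are locally the product of a
model metric and a positive smooth function on $X$. We call them \emph{smooth}.
The form $R(\ell)$ is then smooth on $X$, and the parabolic degree is
$\frac{\ii}{2\pi}\int_XR(\ell)\wedge\omega^{n-1}$.

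A saturated coherent subsheaf $S\subset V$ is \emph{meromorphic} if it extends to
a coherent $\cO_X(*D)$-submodule of $\cV$. Then $\det S$ is locally generated by
a section $\varsigma$ of an exterior power of $\cV$. It is a parabolic line
bundle, whose weight along $D_i$ is the growth exponent of $|\varsigma|$ at a
general point. Its degree is denoted by $\pardeg S$. We also put
\[
\ch_2(V)=-\frac1{8\pi^2}\int_{X'}\tr R(k)^2\wedge\omega^{n-2},
\]
and $\ch_2(V)=0$ if $n=1$. This does not depend on $k$, by Lemma
\ref{lem:transgression}. It is the Chern--Weil expression for the second
parabolic Chern character \cite{Mo06,IS}, evaluated on $[\omega]^{n-2}$. Only the
integral is used below.

\begin{lemma}\label{lem:degree}
Let $h$ be adapted, let $S\subset V$ be a saturated coherent subsheaf on $X'$, and
let $\Theta_S=\ii\tr R(h|_S)$, a closed locally integrable form on $X'$.
\begin{enumerate}
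\item If $S$ is meromorphic, then
$2\pi\pardeg S=\lim_\nu\int\chi_\nu\Theta_S\wedge\omega^{n-1}$.
\item If $\Theta_S$ is integrable for $\omega$, then $S$ is meromorphic.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\Theta_S=\ii R(\ell)-dd^cw$ with
$w=\log(|\varsigma|_h^2/|\varsigma|_\ell^2)$. Locally, up to a slow function,
\[
w=\log\sum_J|g_J|^2\prod_i|z_i|^{2c_{iJ}},
\]
where $g_J$ is holomorphic and divisible by no $z_i$, and $\min_Jc_{iJ}=0$ for
each $i\leq l$. This expression is bounded above. For each $i$ it is bounded below
by some $\log|g_J|^2-C\sum_{j\ne i}t_j$, whose $L^1$ norm on the slices
$\{z_i=\text{const}\}$ is uniformly bounded. So $w$ is integrable for
$\omega_P\wedge\omega^{n-1}$, and \eqref{eq:cutoff} gives
$\int w\,dd^c\chi_\nu\wedge\omega^{n-1}\to0$.

(2) We slice, as in \cite{Si88,LN}. Near a smooth point of $D$, the Pl\"ucker
coordinates of $S$ in a weighted frame define a meromorphic map $f$ from the
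complement of $D$ to a projective space. On almost every transverse disc,
$\Theta_S$ is integrable and $f^*\omega_{FS}=-\Theta_S+dd^cw'$ with $w'=O(t_1)$.
Integration against $\chi(t_1/\nu)$ shows that $f$ has finite area near the
puncture, so it extends to the disc. By Levi's theorem, a meromorphic function
which extends on a set of discs of positive measure extends across the divisor
\cite{Siu}. The rest of $D$ has codimension two and is removable.
\end{proof}

\section{Wild parabolic $G$-Higgs bundles and local systems}\label{s:objects}

\subsection{Definitions}
Let $G=H\exp\fm$ be a real reductive Lie group, not necessarily connected, with
maximal compact subgroup $H$ and Cartan decomposition $\fg=\fh\oplus\fm$. Fix a
representation $\rho:G\to\GL_r\C$ with finite kernel, such that $H$ acts by
unitary matrices and $\fm$ by Hermitian ones. Linear reductive groups and their
finite covers have such representations. For $G=\GL_r\C$ we take the standard
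one.

We treat two kinds of objects on $X'$ together, and distinguish them by a
parameter $\lambda\in\{0,1\}$.
\begin{itemize}
\item For $\lambda=0$, a $G$-Higgs bundle. This is a holomorphic $H^\C$-bundle $E$
with a holomorphic section $\varphi$ of $E(\fm^\C)\otimes\Omega^1$ such that
$[\varphi,\varphi]=0$. We put $V=E(\C^r)$, $\theta=\rho(\varphi)$ and
$\DD=\db+\theta$.
\item For $\lambda=1$, a $G$-local system, that is, a flat $G$-bundle $E$. We let
$\DD$ be the flat connection of $V=E(\C^r)$, and give $V$ the holomorphic
structure $\DD^{0,1}$.
\end{itemize}
A \textbf{$G$-metric} is a reduction of $E$ to $H$, regarded as a Hermitian metric
on $V$. At each point the $G$-metrics form a complete totally geodesic
submanifold $\Sigma$ of the space of all metrics. Its tangent space $\fs_h$ at $h$
consists of the self-adjoint elements of the adjoint bundle of $E$. It is modelled
on $\ii\fh$ if $\lambda=0$ and on $\fm$ if $\lambda=1$. The nearest point
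projection $\pr$ onto $\Sigma$ is smooth, equivariant and $1$-Lipschitz.

\begin{definition}\label{def:wild}
We call $E$ \textbf{wild parabolic} if $V$ is given a parabolic structure which
admits an adapted $G$-metric, and the following holds at each $x\in D$ after a
ramified cover. The matrix of $\DD$ in a weighted frame is meromorphic. There are
a finite set $\cQ\subset\cO_x(*D)$ of functions, distinct modulo $\cO_x$, and
mutually orthogonal idempotents $\hat p_q\in\cE\otimes\hat\cO_x$, $q\in\cQ$, which
have sum $1$ and commute with $\DD$, such that the matrix of
\[
\DD-\sum_{q\in\cQ}dq\,\hat p_q
\]
is $\sum A_j\vartheta_j$ with $A_j\in\cE\otimes\hat\cO_x$.

We call $E$ \textbf{good} if, moreover, each $q$ and each difference $q-q'$ is
holomorphic or a unit divided by a monomial, and the monomials of the differences
are totally ordered by divisibility.
\end{definition}

For $G=\GL_r\C$ the good objects are the good filtered $\lambda$-flat bundles of
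\cite{Mo21}. On a curve every wild parabolic object is good. Goodness will be
needed only in Section \ref{s:passage}.

If adapted $G$-metrics exist locally, then $\pr(k)$ is a global one. The parabolic
$G$-Higgs bundles of \cite{BGM}, with their local metrics $|z|^{-2\alpha}$,
therefore satisfy the definition with $\cQ=\{0\}$. Meromorphically equivalent
bundles give isomorphic objects. The parabolic $G$-local systems of \cite{BGM}
are included through the equivalence between filtered local systems and filtered
regular connections \cite{Si90}. Conversely, our Higgs bundles have weights in
$\ii\fh$, as the next lemma shows. It will not be used later.

\begin{lemma}
Let $\lambda=0$. Near a point of $D$, after a ramified cover, $E$ has a
holomorphic trivialization in which $\prod|z_i|^{-2\alpha_i}$ is adapted, for some
commuting $\alpha_i\in\ii\fh$.
\end{lemma}

\begin{proof}
The reductive group $\rho(H^\C)$ is the stabilizer of a vector with closed orbit
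$O$ in a representation of $\GL_r\C$. So $E$ defines a holomorphic tensor $y$,
with values in $O$ and of constant norm for any $G$-metric. In the multivalued
frame $vz^a$ its entries have the form \eqref{eq:entries}. Hence it has a limit
$y_0\in O$ at the origin, fixed by the monodromies of the frame. After a ramified
cover these generate a dense subgroup of a compact torus $T$. Write them as
$\exp(2\pi\ii\alpha_i)$ with $\alpha_i\in\ii\operatorname{Lie}T$. Write
$y=gy_0$, using a $T$-equivariant holomorphic section of $\GL_r\C\to O$ near
$y_0$. The frame $vz^agz^{-\alpha}$ is single valued, and in it $y=y_0$. After a
constant change of frame it trivializes $E/\ker\rho$, with $T\subset\rho(H)$. It
lifts to $E$ on a further cover.
\end{proof}

\subsection{Stability}
Consider a flag $0=V_0\subsetneq\dots\subsetneq V_m=V$ of $\DD$-invariant
meromorphic subsheaves, with real numbers $\mu_1<\dots<\mu_m$. Let $\Pi_i$ be the
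orthogonal projection onto $V_i$ for a $G$-metric $h$. We call these data a
\textbf{reduction} $\xi$ if
\[
s_{\xi,h}=\sum\mu_i(\Pi_i-\Pi_{i-1})
\]
lies in $\fs_h$ wherever the $V_i$ are subbundles. A weighted flag is a point of
the cone over the boundary at infinity of the space of metrics. The condition says
that this point lies in the cone over the boundary of $\Sigma$, so it does not
depend on $h$. Thus $\xi$ is a reduction of $E$ to a parabolic subgroup, defined
outside codimension two and compatible with $\DD$, together with an antidominant
character. We put
\[
\pardeg\xi=\sum\mu_i(\pardeg V_i-\pardeg V_{i-1}).
\]

Let $\aut$ be the real Lie algebra of sections $a$ of the adjoint bundle which
satisfy $\DD a=0$ and belong to $\cE$. It has finite dimension, and its elements
have constant eigenvalues.

\begin{definition}
We call $E$ \textbf{semistable} if $\pardeg\xi\geq0$ for every reduction $\xi$. We
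call it \textbf{polystable} if, in addition, for every $\xi$ of degree zero some
$a\in\aut$ preserves the flag and acts by $\mu_i$ on $V_i/V_{i-1}$.
\end{definition}

The element $a$ is a reduction to a Levi subgroup compatible with the parabolic
structure. This is therefore the condition of \cite{BGM}, including the vanishing
of the degree on characters of $\fg$. For $G=\GL_r\C$ it says that $(V,\DD)$ is a
direct sum of stable objects of degree zero.

\subsection{Pluriharmonic metrics}
We recall the formalism of \cite{Si90,Mo09}. Let $h$ be any metric on $V$. If
$\lambda=0$, put $\DD_h^\star=\partial_h+\theta^\dagger$. If $\lambda=1$, write
$\DD=\partial^++\db^++\theta+\theta^\dagger$, with $\partial^++\db^+$ unitary and
$\theta$ of type $(1,0)$, and put
$\DD_h^\star=(\partial^+-\theta)-(\db^+-\theta^\dagger)$. In this case the Chern
connection is $\DD-2\theta$. The form $F(h)=[\DD,\DD_h^\star]/(1+\lambda)$ is
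\begin{equation}\label{eq:F}
F=\begin{cases}
R+[\theta,\theta^\dagger]+\partial_h\theta+\db\theta^\dagger&(\lambda=0),\\
R+2[\theta,\theta^\dagger]-2\theta^2+2\theta^{\dagger2}&(\lambda=1).
\end{cases}
\end{equation}
For $\lambda=1$ we also have $F^{1,1}=-2\db^+\theta$. In both cases
$\tr F^{1,1}=\tr R$, the part $F^{1,1}$ is skew-adjoint, and $F^{0,2}$ is the
adjoint of $F^{2,0}$. The metric is \textbf{pluriharmonic} if $F(h)=0$.

Along the path $h_y=he^{ys}$ we have
$\partial_yF=\DD\DD^\star_{h_y}s/(1+\lambda)$. On scalar forms
$\DD\DD^\star=(1+\lambda)\db\partial$. With the Bianchi identities this gives
\begin{align}
\partial_y\tr(sF)&=\tfrac12\db\partial|s|^2
 -\tfrac1{1+\lambda}\tr(\DD s\wedge\DD_{h_y}^\star s),\label{eq:var1}\\
\partial_y\tr F^2&=2\db\partial\tr(sF).\label{eq:var2}
\end{align}
Given a K\"ahler form $\eta$, put $K(h)=\ii\Lambda_\eta F(h)$ and
$\Delta=\Lambda_\eta dd^c$. Integrating \eqref{eq:var1} gives
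\begin{equation}\label{eq:basic}
\tfrac12\Delta|s|^2=\tr\big(s(K(h)-K(he^s))\big)+\cL(s),\qquad
\cL(s)=\tfrac1{1+\lambda}\int_0^1|\DD s|_{h_y}^2\,dy .
\end{equation}
Since $\cL(s)\geq\big|\db|s|\big|^2$, we have in the weak sense
\begin{equation}\label{eq:kato}
\Delta|s|\geq-|K(h)|-|K(he^s)|.
\end{equation}
If $h$ is a $G$-metric, then $K(h)\in\fs_h$. For an arbitrary metric write
$h=\pr(h)e^s$. Then $s$ is orthogonal to $\fs_{\pr(h)}$, so
\begin{equation}\label{eq:projection}
K(h)=0\quad\Longrightarrow\quad\tfrac12\Delta|s|^2=\cL(s).
\end{equation}

Let $S\subset V$ be an invariant subbundle, with orthogonal projection $\Pi$. Let
$\beta=\beta^{1,0}+\beta^{0,1}$ be the block of $\DD$ from $S^\perp$ to $S$, so
that $|\beta|=|\DD\Pi|$. Writing $\DD$ and $\DD^\star$ in blocks, we find
\begin{equation}\label{eq:sub}
F(h|_S)=\Pi F(h)\Pi-\tfrac1{1+\lambda}\,
\beta\wedge\big((\beta^{1,0})^\dagger-(\beta^{0,1})^\dagger\big).
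\end{equation}
All these formulas apply to $R$ in place of $F$, by taking $\lambda=0$ and
$\theta=0$.

\begin{lemma}\label{lem:transgression}
Let $\eta\geq\frac12\omega_P$ be a K\"ahler form on $X'$ for which slow functions
are integrable. Suppose that $|s|$, $|F(h)|_\eta$ and $|K(he^s)|$ are slow. Then
\begin{gather*}
\int\cL(s)\,\eta^n=\int\tr\big(s(K(he^s)-K(h))\big)\eta^n<\infty,\\
\lim_\nu\int\chi_\nu\big(\tr F(he^s)^2-\tr F(h)^2\big)\wedge\eta^{n-2}=0 .
\end{gather*}
\end{lemma}

\begin{proof}
For the first claim integrate \eqref{eq:basic} against $\chi_\nu$. By
\eqref{eq:var1} and \eqref{eq:var2}, $\tr F(he^s)^2-\tr F(h)^2=\db\partial B$
with $|B|\leq C(|s||F(h)|+\cL(s))$. So $B$ is integrable, and \eqref{eq:cutoff}
gives the second claim.
\end{proof}

\section{Initial metric}\label{s:initial}

This section concerns only $(V,\DD)$. The metrics that we construct need not be
$G$-metrics.

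\subsection{Controlled metrics}
For a complex $2$-form $\gamma$ and a positive $(1,1)$-form $\eta$ at a point, put
\[
\kappa_\eta(\gamma)=|\gamma|_\eta+\operatorname{Re}(\ii\Lambda_\eta\gamma).
\]
Here $|dz_j|=1$ when $\eta=\ii\sum dz_j\wedge d\bar z_j$. The function
$\kappa_\eta$ is sublinear.

\begin{definition}
A metric $h$ is \textbf{controlled} if there are $C,p$ such that
\[
\kappa_\eta\big(h(\Xi v,v)\big)\leq C\tau^p|v|_h^2
\qquad\text{for }\Xi=F(h)\text{ and }\Xi=R(h),
\]
at every point, for every vector $v$ and every $\eta\geq\omega_P$.
\end{definition}

The condition holds if $F$ and $R$ are slow, and it is unaffected by adding slow
terms to them. It depends only on the quasi-isometry class of $\omega_P$, and it
can be checked on a ramified cover. It is preserved by orthogonal sums, by tensor
product with a metric whose $F$ and $R$ are slow, and by pull-back under a
coordinate projection.

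\begin{lemma}\label{lem:sub}
The restriction of a controlled metric to an invariant subbundle is controlled.
\end{lemma}

\begin{proof}
The last term of \eqref{eq:sub} contributes to $h(\Xi v,v)$ a form $\gamma$ with
$\ii\Lambda_\eta\gamma=-|\beta^\dagger v|_\eta^2/(1+\lambda)$ and
$|\gamma|_\eta\leq|\beta^\dagger v|_\eta^2/(1+\lambda)$. So
$\kappa_\eta(\gamma)\leq0$.
\end{proof}

The next lemma adapts the gluing of quasi-plurisubharmonic functions in
\cite{Dem}.

\begin{lemma}\label{lem:glue}
Let $h_a$ be finitely many controlled adapted metrics on open sets $\Omega_a$. Let
$\varrho_a,\psi_a$ be smooth functions with values in $[0,1]$, whose $d$ and $dd^c$
are bounded. Suppose that $\varrho_a$ is supported in $\Omega_a$, that
$\varrho_a=1$ near the support of $\psi_a$, and that $\max_a\psi_a=1$. Then, for
large $C$ and $p$, the metric
\[
h=\sum w_ah_a,\qquad w_a=\varrho_a^2\exp(C\tau^p\psi_a),
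\]
is controlled and adapted. If $\lambda=1$ and each $\theta(h_a)$ has polynomial
growth in $|z_1\cdots z_l|^{-1}$, then so does $\theta(h)$.
\end{lemma}

\begin{proof}
Adaptedness is clear. Choose $C,p$ so that $h_a\leq e^{C\tau^p}h_b$ on overlaps.
Taking $b$ with $\psi_b=1$, we get $h_a\leq h$ on $\Omega_a$. The form
$\varrho_a^2\,dd^c\log\varrho_a$ is bounded, and it vanishes unless $\psi_a=0$.
Hence
\[
w_a\,|dd^c\log w_a|\,h_a\leq C'\tau^ph,
\]
and the same holds for $d\log w_a$.

By continuity we may work where each $w_a$ is positive or locally zero. There $h$
is the restriction of $\bigoplus w_ah_a$ to the diagonal, and
$\Xi(w_ah_a)=\Xi(h_a)+\db\partial\log w_a$. The proof of Lemma \ref{lem:sub} gives
\[
\kappa_\eta\big(h(\Xi(h)v,v)\big)\leq
\sum_aw_a\Big(\kappa_\eta\big(h_a(\Xi(h_a)v,v)\big)
+C''|dd^c\log w_a|\,|v|_{h_a}^2\Big),
\]
so $h$ is controlled. For $\lambda=1$, $\theta(h)$ is the compression of
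$\bigoplus(\theta(h_a)-\frac12\partial\log w_a)$ to the diagonal. This gives the
last claim.
\end{proof}

In the next two subsections we work near $x\in D$, on the ramified cover of
Definition \ref{def:wild}.

\subsection{Local model for Higgs bundles}

\begin{proposition}\label{prop:higgs}
If $\lambda=0$, there is a controlled adapted metric near $x$.
\end{proposition}

\begin{proof}
The conditions on the $\hat p_q$ and $A_j$ are polynomial equations over $\cO_x$.
By Artin's theorem \cite{Ar} they have a convergent solution $p_q$. On $p_qV$ we
have $\theta=dq+\sum A_j\vartheta_j$, with commuting $A_j\in\cE$.

For $i\leq l$ the eigenvalues of $A_i$ are constant along $z_i=0$. Indeed, up to the
degree of the cover, they are the residues of the eigenvalues of $\theta$ on discs
transverse to $D_i$. Their symmetric functions, taken over all $q$, are therefore
holomorphic functions on the compact manifold $D_i$.

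Split each $p_q$ according to the joint eigenvalues $\alpha\in\C^l$ of
$A_1,\dots,A_l$ at $x$. We obtain idempotents $p_c\in\cE$, $c=(q,\alpha)$, with
\[
\theta p_c=\Big(dq+\sum_{i\leq l}\alpha_i\vartheta_i\Big)p_c+\sum_jN_j\vartheta_j .
\]
The $N_j\in\cE$ depend on $c$ and commute. For $i\leq l$ the Cayley--Hamilton
theorem gives $N_i^r=\sum_{m<r}f_{im}N_i^m$, with $f_{im}$ holomorphic and
divisible by $z_i$.

Let $W_c$ be a sum of copies of $V$ indexed by $\mathbf m\in\{0,\dots,r-1\}^l$. Give
it the metric $\sum t^{2\mathbf m}|w_{\mathbf m}|^2$, where $|\cdot|$ is a model
metric. Let $J_i$ be the companion matrix of the above relation, acting on the
index $m_i$. Thus $(J_iw)_{m_i}=w_{m_i+1}$ for $m_i<r-1$, and
$(J_iw)_{r-1}=\sum f_{im}w_m$. Give $W_c$ the Higgs field
\[
dq+\sum_{i\leq l}(\alpha_i+J_i)\vartheta_i+\sum_{j>l}N_j\vartheta_j .
\]
The Chern curvature of $W_c$ is bounded. The matrix $J_i$ and its covariant
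derivative are $O(1/t_i)$. For $j>l$, $N_j$ and its covariant derivative are
bounded by \eqref{eq:entries}. Closed scalar forms do not contribute to $F$, so
$F$ is bounded on $W_c$.

The map
\[
\iota:V\to\bigoplus_cW_c,\qquad
\iota(v)=(N_1^{m_1}\cdots N_l^{m_l}p_cv)_{c,\mathbf m},
\]
is a morphism of Higgs bundles, and
$C^{-1}|v|\leq|\iota v|\leq C(t_1\cdots t_l)^r|v|$. The induced metric is adapted,
and it is controlled by Lemma \ref{lem:sub}.
\end{proof}

\subsection{Local model for local systems}
Let $\lambda=1$. The $\hat p_q$ may now diverge, and we truncate them. Fix a
non-empty $I\subset\{1,\dots,l\}$. Let $\cJ$ be the ideal generated by the $z_i$,
$i\in I$, and put
\[
|z_I|=\max_{i\in I}|z_i|,\qquad z'=\prod_{j\leq l,\ j\notin I}z_j .
\]
Divide $\cQ$ into classes $c$, two elements being equivalent if their difference
has no pole along any $z_i$, $i\in I$. Choose $q_c\in c$ and put
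$\hat p_c=\sum_{q\in c}\hat p_q$. The following convergence property is well known
for good connections \cite{Mo11,Ke}.

\begin{lemma}\label{lem:frame}
There is an $m$ such that, for each $M$, some weighted frame is divided into blocks
indexed by $c$, and
\[
\DD=d+\bigoplus_c\Big(dq_c+\sum_jA_{c,j}\vartheta_j\Big)+\sum_jB_j\vartheta_j ,
\]
with $z'^mA_{c,j}\in\cE$ and $(z_1\cdots z_l)^mB_j\in\cJ^M\cE$. The $A_{c,j}$ are
truncations modulo $\cJ^M$ of the coefficients of $\DD-dq_c$ in a formal frame of
the image of $\hat p_c$, and this formal frame is independent of $M$.
\end{lemma}

\begin{proof}
Let $i\in I$, and let $\Bbbk$ be the field of meromorphic germs in the variables
other than $z_i$. By the Levelt--Turrittin theorem \cite{Le}, a connection over
$\Bbbk((z_i))$ decomposes uniquely according to its exponential factors, after an
algebraic extension of $\Bbbk$ and extraction of a root of $z_i$. By uniqueness,
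the projectors for $\DD_{z_i\partial_i}$ are the sums of the $\hat p_q$ with a given
polar part in $z_i$. Their Taylor coefficients in $z_i$ are therefore formal series
algebraic over $\Bbbk$, so they converge \cite{Ar}. Each $\hat p_c$ is a product of
such projectors. Hence it converges modulo every power of $\cJ$.

Evaluate the entries \eqref{eq:entries} of the $\hat p_c$ at the origin. After a
constant change of frame preserving the weights, the results are diagonal
idempotents $p_c^0$. The element $\hat g=\sum\hat p_cp_c^0$ is invertible in
$\cE\otimes\hat\cO_x$ and conjugates $p_c^0$ to $\hat p_c$. In the formal frame given
by $\hat g$ the formula holds with $B_j=0$. Now truncate $\hat g$ and the matrices
$z'^mA_{c,j}$ modulo $\cJ^M$.
\end{proof}

\begin{proposition}\label{prop:flat}
If $\lambda=1$, there is a controlled adapted metric near $x$ for which $\theta$
has polynomial growth.
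\end{proposition}

\begin{proof}
We argue by induction on $l$, for all germs satisfying the local condition of
Definition \ref{def:wild} without ramification. If $l=0$, any smooth metric will
do. For $l>0$ we construct a metric $h_I$ for each $I$ and glue these metrics.

\emph{The graded connection.} Use the frame of Lemma \ref{lem:frame}. For
$A\in\cE[1/z']$, let $\gr A$ be the limit of its matrix in the multivalued frame as
$z_i\to0$, $i\in I$. Thus $\gr$ keeps the entries between vectors with the same
weights $(a_i)_{i\in I}$, and restricts them to $D_I=\{z_i=0,\ i\in I\}$. It is an
algebra homomorphism, and it commutes with the vector fields dual to the
$\vartheta_j$. So the connection
\[
\DD^0=d+\bigoplus_c\Big(dq_c+\sum_j\gr A_{c,j}\,\vartheta_j\Big)
\]
is flat, and its matrix is independent of $M$. It follows that
$\nabla_c=d+\sum_{j\notin I}\gr A_{c,j}\vartheta_j$ is a flat connection on $D_I$,
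with poles on $z'=0$. The matrices $\gr A_{c,i}$ and the diagonal matrices of
weights $a_i$, $i\in I$, commute and are $\nabla_c$-parallel. They belong to $\cE$,
because $z_i\partial_i(q-q_c)$ vanishes on $D_I$ for $q\in c$. The idempotents
$\gr\hat p_q$ show that $\nabla_c$ satisfies the local condition of Definition
\ref{def:wild}, with the functions $(q-q_c)|_{D_I}$. Let $h_c$ be the metric given
by the induction hypothesis.

Let $p_{\alpha,a}$ be the joint spectral projectors of $(\gr A_{c,i},a_i)_{i\in I}$,
and let $N_i$ be the nilpotent part of $\gr A_{c,i}$. Let $W_{c,\alpha,a}$ be a sum
of copies of the pull-back of $(\nabla_c,h_c)$, indexed by
$\mathbf m\in\{0,\dots,r-1\}^I$. Multiply the metric of each copy by
$t^{2\mathbf m}\prod_I|z_i|^{-2a_i}$, and take the connection
\[
\nabla_c+dq_c+\sum_{i\in I}(\alpha_i+J_i)\vartheta_i ,
\]
where $J_i$ is the nilpotent shift in $m_i$. This is the tensor product of the
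pull-back with a flat bundle whose $R$ is bounded and whose $\theta$ is the sum of a
scalar and a bounded form. By \eqref{eq:F} it is controlled. The map
$v\mapsto(N^{\mathbf m}p_{\alpha,a}v)$ embeds $(V,\DD^0)$ in
$\bigoplus W_{c,\alpha,a}$ as a flat subbundle. The induced metric $h_I$ is adapted
and is controlled for $\DD^0$. The blocks $c$ are orthogonal.

\emph{The error.} The form $\theta$ of $(\DD^0,h_I)$ is
$\theta^0=\frac12\bigoplus dq_c+\theta'$. We have $\DD-\DD^0=A'+B$, where $A'$ is
block diagonal and $B=\sum B_j\vartheta_j$. Up to factors $e^{C\tau^p}$,
\[
|\theta'|\leq|z'|^{-m},\qquad |A'|\leq|z_I|^\epsilon|z'|^{-m},\qquad
|B|\leq|z_I|^M|z_1\cdots z_l|^{-m}.
\]
Here $m$ has been increased if necessary, and $m$ and $\epsilon>0$ are independent
of $M$. Passing from $\DD^0$ to $\DD$ leaves $R$ unchanged and adds $\frac12(A'+B)$
to $\theta$. The form $\bigoplus dq_c$ is scalar on each block. So, by \eqref{eq:F},
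the change in $F$ is at most a constant times
\begin{equation}\label{eq:error}
|A'|\,(|A'|+|\theta'|)+|B|\,(|B|+|A'|+|\theta^0|).
\end{equation}

\emph{Gluing.} Put $x_i=\log t_i$. For $L>0$ and $\delta\geq0$ let
$\Omega_I^\delta$ be the region where
\[
x_i-x_j\geq L-\delta,\qquad |x_i-x_{i'}|\leq lL+\delta
\qquad(i,i'\in I,\ j\leq l,\ j\notin I).
\]
The regions $\Omega_I^0$ cover the complement of $D$: arrange the $x_i$ in
decreasing order and cut at the first gap of size at least $L$, if there is one.
If $L$ is large, the first term of \eqref{eq:error} is bounded on $\Omega_I^3$ by a
positive power of $|z_I|$. With $L$ fixed, every $t_j$ is $O(-\log|z_I|)$ on
$\Omega_I^3$. So the factors $e^{C\tau^p}$ are harmless, and the second term is
bounded if $M$ is large. Thus $h_I$ is controlled for $\DD$ on $\Omega_I^3$.

The forms $dx_i$ and $dd^cx_i$ are bounded. We may therefore apply Lemma
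\ref{lem:glue}, taking for $\varrho_I$ and $\psi_I$ products of cut-off functions of
the differences $x_i-x_j$.
\end{proof}

In both cases, sum the local metric over the Galois group of the ramified cover. The
sum is controlled by Lemma \ref{lem:sub}, and it descends. Lemma \ref{lem:glue},
applied to a finite cover of $X$, now gives a controlled adapted metric on all of
$X'$.

\subsection{Choice of the K\"ahler form}

\begin{proposition}\label{prop:kahler}
Let $h_0$ be a controlled adapted metric on $X'$. There is a K\"ahler form
$\omega_0=\omega-dd^c\sigma\geq\frac12\omega_P$ on $X'$, with
$C^{-1}\tau\leq\sigma\leq C\tau$, for which:
\begin{enumerate}
\item $F(h_0)$ and $R(h_0)$ are slow;
\item $d\sigma$ and $\Delta\sigma$ are bounded, and $\Delta\sigma\leq-\frac12$
outside a compact set;
\item slow functions are integrable;
\item every closed integrable $(j,j)$-form $\Theta$ on $X'$ satisfies
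$\int\Theta\wedge\omega_0^{n-j}=\int\Theta\wedge\omega^{n-j}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Sum the inequality defining a controlled metric over an orthonormal basis, and use
$\tr F^{1,1}=\tr R$. For every $\eta\geq\omega_P$ we get
\begin{equation}\label{eq:trace}
C^{-1}\big(|F(h_0)|_\eta+|R(h_0)|_\eta\big)\leq C\tau^p-\ii\Lambda_\eta\tr R(h_0).
\end{equation}
Letting $\eta$ tend to infinity in all directions but one gives
$\ii\tr R(h_0)\leq C\tau^p\omega_P$.

Let $\ell$ be a smooth metric on $\det V$. After increasing $p$ and $C$, the function
$\phi=\log(\det h_0/\ell)+C\tau^p$ is comparable to $\tau^p$, and
$dd^c\phi+\ii\tr R(h_0)=O(\tau^p)$. So $\Theta_0=dd^c\phi+C'\tau^p\omega_P$ is
positive for large $C'$. Put $g=\tau^{-p}$ and $f=g^2\phi^2$. The function $f$ is
bounded, and $|dg|+|dd^cg|\leq Cg$. Expand $dd^cf$ and apply the Cauchy--Schwarz
inequality to the cross terms. This gives
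\begin{align*}
dd^cf+C\omega_P&\geq2g^2\phi\,\Theta_0+g^2\ii\,\partial\phi\wedge\db\phi+\omega_P\\
&\geq c\,\tau^{-p}\Theta_0+c\,\ii\,\partial f\wedge\db f
\end{align*}
for some $c>0$. Put $\sigma=\epsilon_0\tau-\delta f$, so that
$\omega_0=\omega_P+\delta\,dd^cf$. For small $\delta>0$ we have
$\sigma\geq\epsilon_0\tau/2$ and
\[
\omega_0\geq(1-\tfrac1{4n})\omega_P+\delta c\,\tau^{-p}\Theta_0
+\delta c\,\ii\,\partial f\wedge\db f .
\]
So $\Lambda_{\omega_0}\Theta_0$ is slow, and \eqref{eq:trace} with $\eta=2\omega_0$
gives (1). Also $d\sigma$ is bounded.

We have $\Delta\sigma=\Lambda_{\omega_0}\omega-n$. The eigenvalues of $\omega$
relative to $\omega_0$ are at most $2n/(2n-1)$, and the smallest tends to zero at
$D$. Hence $\limsup\Delta\sigma\leq-n/(2n-1)$ at $D$, which proves (2).

For any $p\geq1$ it follows that
\begin{equation}\label{eq:barrier}
\Delta\sigma^{p+1}\leq-\tfrac12\sigma^p\quad\text{outside a compact set}.
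\end{equation}
By Stokes' formula, the integral of $\Delta\sigma^{p+1}$ over a regular sublevel set
of $\sigma$ is non-negative. This proves (3).

Finally,
\[
\int\chi_\nu\Theta\wedge(\omega^{n-j}-\omega_0^{n-j})
=\sum_{a+b=n-j-1}\int\sigma\,dd^c\chi_\nu\wedge\Theta\wedge\omega^a\wedge\omega_0^b .
\]
The form $\sigma\,dd^c\chi_\nu$ is uniformly bounded and supported in
$\{\tau\geq\nu\}$. So the right-hand side tends to zero, which proves (4).
\end{proof}

\subsection{Characteristic numbers of the initial metric}

\begin{proposition}\label{prop:numbers}
Let $h_0$ and $\omega_0$ be as in Proposition \ref{prop:kahler}.
\begin{enumerate}
\item Let $S\subset V$ be an invariant saturated coherent subsheaf on $X'$ with
$\DD\Pi\in L^2(\omega_0)$. Then $S$ is meromorphic, and
\[
2\pi n\pardeg S=\int\Big(\tr\big(\Pi K(h_0)\big)
-\tfrac1{1+\lambda}|\DD\Pi|^2\Big)\omega_0^n .
\]
\item If $n\geq2$, then $\int\tr F(h_0)^2\wedge\omega_0^{n-2}=-8\pi^2\ch_2(V)$.
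\end{enumerate}
\end{proposition}

\begin{proof}
In this proof forms are measured with $\omega_0$.

(1) By \eqref{eq:sub}, $\Theta_S$ is integrable for $\omega_0$, and the integrand
above is $\Lambda_{\omega_0}\Theta_S$. Since $\omega\leq C\omega_0$, the form
$\Theta_S$ is also integrable for $\omega$. Apply Lemma \ref{lem:degree} and
Proposition \ref{prop:kahler}(4).

(2) Apply Lemma \ref{lem:transgression} to the Chern curvatures of $k$ and $h_0$,
and Proposition \ref{prop:kahler}(4) to $\tr R(k)^2$. This gives the formula with
$R(h_0)$ in place of $F(h_0)$. It remains to compare the two integrals.

Let $\lambda=1$ and $\Phi=\theta+\theta^\dagger$. Using \eqref{eq:F}, $\tr\Phi^4=0$
and $\db^+\theta^\dagger=0$, we find
\[
\tr R^2-(\tr F^2)^{2,2}=8\tr\big(\db^+\theta\wedge[\theta,\theta^\dagger]\big)
=8\,\db\tr(\theta^2\theta^\dagger).
\]
By \eqref{eq:F}, $\Phi^2$ is slow. By Lemma \ref{lem:matrices}(2) so is
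$\tr\Phi^3$, whose $(2,1)$-part is $3\tr(\theta^2\theta^\dagger)$. Integration
against $\chi_\nu\omega_0^{n-2}$ finishes this case.

Let $\lambda=0$. Using $\theta^2=0$ and $\db\partial_h\theta=[R,\theta]$, we find
\[
(\tr F^2)^{2,2}-\tr R^2=2\,\db\partial\tr(\theta\wedge\theta^\dagger).
\]
Let $\zeta_1,\dots,\zeta_r$ be the joint eigenvalues of $\theta$, which are
multivalued $1$-forms, and let $\gamma=\sum\zeta_j\wedge\bar\zeta_j$. The form
$[\theta,\theta^\dagger]=F^{1,1}-R$ is slow. By Lemma \ref{lem:matrices}(1) so is
$\tr(\theta\wedge\theta^\dagger)-\gamma$. It is therefore enough to show that
$\gamma$ is closed on $X'$.

Take the closure of a component of the spectral variety of $\theta$ in the
projective completion of $T^*X$. Let $Y$ be a compact K\"ahler resolution of it on
which the preimage $D_Y$ of $D$ has normal crossings, and let $\zeta$ be the
tautological form. By the decomposition in the proof of Proposition
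\ref{prop:higgs}, at a general point of $D_Y$ and after a ramified cover, $\zeta$ is
the sum of some $dq$ and a logarithmic form. So $d\zeta$ is a logarithmic $2$-form
which is exact on $Y\smallsetminus D_Y$. By Deligne's theorem \cite[\S3.2]{De}, whose
proof holds for compact K\"ahler $Y$, global logarithmic forms inject into
$H^*(Y\smallsetminus D_Y,\C)$. Hence $d\zeta=0$. The form $\gamma$ is a sum of direct
images of the forms $\zeta\wedge\bar\zeta$, so it is closed.
\end{proof}

\section{Hitchin--Kobayashi correspondence}\label{s:HK}

\subsection{The correspondence}

\begin{theorem}\label{th:main}
Let $(X,\omega)$ be a compact K\"ahler manifold with a simple normal crossing
divisor $D$. Let $E$ be a wild parabolic $G$-Higgs bundle or $G$-local system on
$(X,D)$. Then $E$ admits an adapted pluriharmonic $G$-metric if and only if it is
polystable and $\ch_2(V)=0$. Two such metrics differ by an automorphism $\exp a$
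with $a\in\aut$. Moreover, every polystable $E$ satisfies $\ch_2(V)\leq0$.
\end{theorem}

\subsection{The conditions are necessary}
Let $h$ be an adapted pluriharmonic $G$-metric. Lemma \ref{lem:transgression},
applied to $h_0$ and $h$, and Proposition \ref{prop:numbers}(2) give $\ch_2(V)=0$.

By \eqref{eq:sub} and Lemma \ref{lem:degree}, an invariant meromorphic subsheaf has
degree at most zero, with equality only if $\DD\Pi=0$. Also $\pardeg V=0$. So every
reduction satisfies
\[
\pardeg\xi=-\sum_{i<m}(\mu_{i+1}-\mu_i)\pardeg V_i\geq0 .
\]
If equality holds, then $\DD s_{\xi,h}=0$ outside codimension two, and $s_{\xi,h}$
extends holomorphically to $X'$. It has constant norm for $h$, so it belongs to
$\aut$. Hence $E$ is polystable.

\subsection{The central part}
Assume now that $E$ is polystable. Let $\fa\subset\aut$ be maximal among the abelian
subspaces whose elements are diagonalizable with real eigenvalues. Let
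$V=\bigoplus V_\varpi$ be its weight decomposition. Call a metric \emph{split} if
this decomposition is orthogonal, that is, if the elements of $\fa$ are
self-adjoint.

Restrict a controlled adapted metric to the $V_\varpi$ and take the orthogonal sum.
This gives a split controlled adapted metric $h_0$. Let $\omega_0$ be its K\"ahler
form. Until the end of the existence proof, $K$, $\Delta$ and all integrals of
functions refer to $\omega_0$.

The $G$-metric $h_G=\pr(h_0)$ is adapted. It is also split. Indeed, the vector field
defined by $a\in\fa$ on the space of metrics has squared length
\[
|a+a^\dagger|^2=4\tr a^2+|a-a^\dagger|^2,
\]
and $\pr$ does not increase this length. In particular $\fa\subset\fs_{h_G}$. So
both $a$ and $-a$ define reductions, and semistability gives
\begin{equation}\label{eq:central}
\sum\varpi(a)\pardeg V_\varpi=0\qquad(a\in\fa).
\end{equation}

Choose smooth metrics $\ell_\varpi$ on $\det V_\varpi$ whose curvatures are
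$\omega$-harmonic. Define an $\fa\otimes\C$-valued harmonic $(1,1)$-form $\Gamma$ on
$X$ by
\[
\tr(a\Gamma)=\sum\varpi(a)R(\ell_\varpi)\qquad(a\in\fa).
\]
By \eqref{eq:central}, $\Lambda_\omega\Gamma=0$. The function
$K_\Gamma=\ii\Lambda_{\omega_0}\Gamma$ is bounded and $\fa$-valued. Call a split
metric $h$ \emph{normalized} if
\[
\sum\varpi(a)\log\big(\det(h|_{V_\varpi})/\ell_\varpi\big)=0\qquad(a\in\fa).
\]
Then $F^{1,1}(h)-\Gamma$ is orthogonal to $\fa$. For any split $h$ there is a unique
function $f:X'\to\fa$ such that $he^f$ is normalized, and $f$ is slow if $h$ is
adapted. We may therefore assume that $h_G$ is normalized.

\subsection{Proof that polystability is sufficient}

\begin{proposition}\label{prop:HE}
There is a normalized adapted $G$-metric $h$ with $K(h)=K_\Gamma$.
\end{proposition}

The proof combines an exhaustion by Dirichlet problems, as in \cite{Mo20,ZZZ}, with
Simpson's rescaling argument \cite[\S5]{Si88}. We take boundary values from $h_G$,
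but make all estimates relative to $h_0$.

\begin{proof}
\emph{The Dirichlet problem.} Exhaust $X'$ by connected relatively compact smooth
domains $X_j$. On $X_j$ there is a unique metric $h_j'$ with $K(h_j')=0$ and boundary
value $h_G$. For $\lambda=0$ see \cite{Do92} and \cite[Theorem 5.1]{ZZZ}. For
$\lambda=1$ this is the Dirichlet problem for twisted harmonic maps \cite{Ha,Co92}.
By uniqueness $h_j'$ is split. By \eqref{eq:projection} its squared distance to
$\Sigma$ is subharmonic, so $h_j'$ is a $G$-metric.

Let $h_j=h_j'e^{f_j}$ be its normalization. It is a $G$-metric with the same boundary
value. Since $K(h_j)=-\Delta f_j$ takes values in $\fa$, we have $K(h_j)=K_\Gamma$.
Write $h_j=h_0e^{s_j}$.

\emph{The barrier.} Choose $p\geq1$ such that $|K(h_0)|$ and $d(h_0,h_G)$ are
$O(\sigma^p)$. Put $b=C\sigma^{p+1}$ with $C$ large. By \eqref{eq:kato} and
\eqref{eq:barrier}, the function $|s_j|-b$ is subharmonic outside a fixed compact set
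$X_0$. It is negative on $\partial X_j$. Hence
\begin{equation}\label{eq:bound}
|s_j|\leq m_j+b,\qquad m_j=\max_{X_0}|s_j| .
\end{equation}

Suppose that a subsequence of $m_j$ is bounded. On any ball, multiplication by a
fixed $e^f$ with $f$ valued in $\fa$ reduces the equation to $K=0$. Solutions of this
equation which are bounded in $C^0$ are bounded in $C^\infty$ in the interior
(\cite[Proposition 1]{BS} for $\lambda=0$, \cite{Ch} for $\lambda=1$). So a
subsequence converges to a solution, which is adapted by \eqref{eq:bound}. It remains
to exclude the case $m_j\to\infty$.

\emph{Rescaling.} Suppose that $m_j\to\infty$, and put $u_j=s_j/m_j$. The
non-negative functions $m_j+b-|s_j|$ have Laplacians locally bounded above, and their
minima on $X_0$ are bounded. By the weak Harnack inequality they are bounded in
$L^1_{loc}$. In particular $|u_j|\to1$ in $L^1_{loc}$. For a smooth compactly
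supported function $\psi\geq0$, \eqref{eq:basic} now gives
\[
\int\psi\,\cL(s_j)=\tfrac12\int(|s_j|^2-m_j^2)\Delta\psi+O(m_j)=O(m_j).
\]
Moreover
\begin{equation}\label{eq:rescale}
\frac{\cL(s_j)}{m_j}=\frac1{1+\lambda}\int_0^{m_j}|\DD u_j|^2_{h_0e^{yu_j}}\,dy .
\end{equation}
So $u_j$ is bounded in $W^{1,2}_{loc}\cap L^\infty_{loc}$. A subsequence converges,
weakly and almost everywhere, to a self-adjoint section $u$ with $|u|=1$. This section
commutes with $\fa$. By normalization, $\tr(as_j)$ is independent of $j$ for
$a\in\fa$. Hence
\begin{equation}\label{eq:orth}
\tr(au)=0\qquad(a\in\fa).
\end{equation}

\emph{The global inequality.} Since $s_j$ does not vanish on $\partial X_j$, we test
\eqref{eq:basic} against $\psi_j=(1-b/|s_j|)_+$. This Lipschitz function has compact
support in $X_j$ and tends to $1$ almost everywhere. By \eqref{eq:bound},
$\psi_j|u_j|\leq1$. Normalize the scalar product of gradients so that
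$\int f\Delta g=-\int\langle df,dg\rangle$. Then
\begin{align*}
\tfrac12\int\psi_j\Delta|s_j|^2
&=\int_{|s_j|>b}\Big(\langle db,d|s_j|\rangle-\frac b{|s_j|}\big|d|s_j|\big|^2\Big)\\
&\leq-\int(|s_j|-b)_+\Delta b+\int|db|^2 .
\end{align*}
The functions $\Delta b$ and $|db|^2$ are slow, and
$\int\Delta b=\lim\int b\,\Delta\chi_\nu=0$. After division by $m_j$, the right-hand
side tends to zero by dominated convergence. We now use \eqref{eq:basic},
\eqref{eq:rescale}, \eqref{eq:orth} and weak lower semicontinuity. For every $T>0$,
and hence for $T=\infty$, we get
\begin{equation}\label{eq:limit}
\int\tr\big(uK(h_0)\big)+\frac1{1+\lambda}\int\!\!\int_0^T|\DD u|^2_{h_0e^{yu}}\,dy\leq0 .
\end{equation}

\emph{The reduction.} Consider the component of $\DD u$ which maps the
$\mu'$-eigenspace of $u$ to the $\mu$-eigenspace. Its squared norm appears in
\eqref{eq:limit} with the coefficient $\int_0^\infty e^{y(\mu-\mu')}dy$. So it
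vanishes if $\mu\geq\mu'$, and otherwise the coefficient is $1/(\mu'-\mu)$. It follows
that the real functions $\tr u^i$ are constant. Thus $u$ has constant eigenvalues
$\mu_1<\dots<\mu_m$.

Let $\Pi_i$ be the projection onto the sum of the first $i$ eigenspaces. Then
$(1-\Pi_i)\DD\Pi_i=0$, and the inner integral in \eqref{eq:limit} equals
$\sum(\mu_{i+1}-\mu_i)|\DD\Pi_i|^2$. By the theorem of Uhlenbeck and Yau \cite{UY}, an
orthogonal projection $\Pi$ of class $W^{1,2}_{loc}$ with $(1-\Pi)\db\Pi=0$ defines a
saturated coherent subsheaf. We obtain invariant subsheaves $V_i$ on $X'$. They are
meromorphic by Proposition \ref{prop:numbers}(1). Since
$u=\mu_m-\sum(\mu_{i+1}-\mu_i)\Pi_i$, the same proposition turns \eqref{eq:limit} into
\[
\sum\mu_i(\pardeg V_i-\pardeg V_{i-1})\leq0 .
\]
At almost every point, the metrics $h_j=h_0e^{m_ju_j}\in\Sigma$ converge to the point
at infinity defined by $u$. This point therefore lies in the boundary of $\Sigma$. So
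$(V_i,\mu_i)$ is a reduction, and its degree is zero by semistability.

By polystability some $a\in\aut$ acts by $\mu_i$ on $V_i/V_{i-1}$. Let $a_0\in\aut$ be
its component of weight zero for the adjoint action of $\fa$. The flag is
$\fa$-invariant, so $a_0$ also acts by $\mu_i$ on $V_i/V_{i-1}$. Thus $a_0$ is
diagonalizable with real eigenvalues and commutes with $\fa$. By maximality
$a_0\in\fa$. But $\tr(a_0u)=|u|^2=1$, contrary to \eqref{eq:orth}.
\end{proof}

Let $h$ be the metric of Proposition \ref{prop:HE}. If $n=1$, then $\Gamma=0$ and
$F(h)=0$. Let $n\geq2$. The $(1,1)$-part of $F(h)-\Gamma$ is $\omega_0$-primitive and
orthogonal to $\fa$. The Hodge--Riemann relations give
\[
\tr F(h)^2\wedge\omega_0^{n-2}
=\tfrac1{n(n-1)}|F(h)-\Gamma|^2\omega_0^n+\tr\Gamma^2\wedge\omega_0^{n-2}.
\]
Integrate against $\chi_\nu$. On the left use Lemma \ref{lem:transgression} and
Proposition \ref{prop:numbers}(2). On the right use Proposition \ref{prop:kahler}(4)
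and $\Lambda_\omega\Gamma=0$. The result is
\[
-8\pi^2n(n-1)\ch_2(V)=\int|F(h)-\Gamma|_{\omega_0}^2\,\omega_0^n
+\int|\Gamma|_\omega^2\,\omega^n .
\]
Hence $\ch_2(V)\leq0$, and equality forces $F(h)=0$.

\subsection{Uniqueness up to automorphism}
Let $h$ and $he^s$ be adapted pluriharmonic $G$-metrics, so that $s\in\fs_h$. Lemma
\ref{lem:transgression} with $\eta=\omega_P$ gives $\DD s=0$. Then $s$ has constant
norm, so $s\in\aut$. The two metrics differ by the automorphism $e^{s/2}$. This
completes the proof of Theorem \ref{th:main}.\qed

\begin{corollary}\label{cor:linear}
Suppose that $\ch_2(V)=0$, as is always the case on a curve. Then $E$ is polystable if
and only if $(V,\DD)$ is polystable of degree zero.
\end{corollary}

\begin{proof}
Apply Theorem \ref{th:main} to $G$ and to $\GL_r\C$. We need only show that, if $h$ is
an adapted pluriharmonic metric on $V$, then so is $\pr(h)$. Write $h=\pr(h)e^s$, so
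that $|s|$ is slow. Integrating \eqref{eq:projection} against $\chi_\nu\omega_P^n$
gives $\DD s=0$. Hence $F(\pr(h))=F(h)=0$.
\end{proof}

\section{From Higgs bundles to local systems and back}\label{s:passage}

A pluriharmonic $G$-metric turns a $G$-Higgs bundle on $X'$ into a $G$-local system,
with connection $\db+\partial_h+\theta+\theta^\dagger$. It turns a $G$-local system
into the $G$-Higgs bundle $(\db^+,\theta)$. The two constructions are inverse to each
other. We must follow the parabolic structures through them.

A Higgs bundle with a pluriharmonic metric is a \emph{good wild harmonic bundle}
\cite{Mo11} if the following holds near each point of $D$, after a ramified cover. On
the complement of $D$ it is a direct sum of Higgs bundles with fields
$dq+\sum A_j\vartheta_j$. Here the $q$ satisfy the goodness condition of Definition
\ref{def:wild}, the characteristic polynomials of the $A_j$ extend holomorphically
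across $D$, and that of $A_i$ is constant on $z_i=0$ for $i\leq l$. We use the
following local result, which does not require projectivity.

\begin{theorem}[Mochizuki {\cite[Theorem 7.4.3 and Chapter 21]{Mo11}}]\label{th:moch}
Consider a good wild harmonic bundle with metric $h$. For both its Higgs bundle and its
flat bundle, the growth of holomorphic sections with respect to $h$ defines a good
filtered $\lambda$-flat bundle. The metric $h$ and the model metrics are mutually
bounded up to a power of $\sum t_i$.
\end{theorem}

If we start from a good Higgs bundle, the hypothesis holds by the first two paragraphs
of the proof of Proposition \ref{prop:higgs}. For the other direction we need the next
statement, of which versions appear in \cite{Mo11}.

\begin{proposition}\label{prop:good}
An adapted pluriharmonic metric $h$ on a good wild parabolic local system defines a
good wild harmonic bundle.
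\end{proposition}

\begin{proof}
Work on the ramified cover at $x\in D$. Let $\zeta$ run over the joint eigenvalues of
$2\theta$. We measure $1$-forms by their coefficients in the coframe $(\vartheta_j)$.

Along a path $h'e^{ys}$, the derivative of the Chern connection has norm at most
$|\DD s|$. Apply Lemma \ref{lem:transgression} to the pair $(h_0,h)$, and with
$\DD=\db$ to the pair $(k,h_0)$. It shows that the Chern connections of $h$ and $k$
differ by $O(e^{C\tau^p}g)$, with $g\in L^2(\omega_P^n)$. Now $2\theta$ is the
difference between $\DD$ and the Chern connection of $h$. Near a point of $\{z_i=0\}$
lying on no other component, Lemma \ref{lem:frame} with $I=\{i\}$ therefore gives
$2\theta=\bigoplus dq_c+O(e^{C\tau^p}(1+g))$. Hence
\[
\min_{q\in\cQ}|\zeta-dq|\leq Ce^{C\tau^p}(1+g).
\]
By the mean value inequality the symmetric functions of the $\zeta$ are meromorphic
there, and by Hartogs' theorem they are meromorphic near $x$. At a general point of
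$\{z_i=0\}$ each branch $\zeta$ is a Puiseux series in $z_i$. Since
$|z_i|^{-\epsilon}e^{-C\tau^p}\notin L^2(\omega_P^n)$ for $\epsilon>0$, some $\zeta-dq$
is bounded.

Let $Z$ be the normalization of a local irreducible component of the spectral variety,
extended as a finite cover of a neighbourhood of $x$. Say that $q$ \emph{serves} a
component of the preimage of $D$ if $\zeta-dq$ is bounded at its general point. Let
$\cQ'\subset\cQ$ be a minimal set serving all the components.

Suppose that $\cQ'$ has more than one element. Let $z^m$ be the largest monomial
attached to a difference in $\cQ'$. Choose $i$ with $m_i>0$, and $q_0\in\cQ'$. The
function $f=z^m(\zeta-dq_0)(z_i\partial_i)$ is bounded in codimension one, so it is
holomorphic on $Z$. If $q$ serves a component above $\{z_j=0\}$ with $m_j>0$, then
$f=z^mz_i\partial_i(q-q_0)$ on that component. At the point above $x$ we get
\[
f=-m_i\,\big(z^m(q-q_0)\big)(x).
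\]
The $q\in\cQ'$ satisfying this equation form a non-empty proper subset. A component
above $\{z_j=0\}$ with $m_j=0$ is served by every element of $\cQ'$. This contradicts
minimality.

So a single $\zeta-dq$ has holomorphic coefficients on $Z$. For $q\ne q'$ we have
$|dq-dq'|\to\infty$ at $x$. The parts of the spectral variety belonging to different
$q$ are therefore disjoint near $x$. They give the required decomposition, with the
functions $q/2$. The eigenvalues of the residues are constant, as in the proof of
Proposition \ref{prop:higgs}.
\end{proof}

\begin{theorem}\label{th:bijection}
Let $(X,\omega)$ be a compact K\"ahler manifold with a simple normal crossing divisor
$D$. Adapted pluriharmonic metrics define a bijection between the isomorphism classes
of
\begin{enumerate}
\item polystable good wild parabolic $G$-Higgs bundles with $\ch_2=0$, and
\item polystable good wild parabolic $G$-local systems with $\ch_2=0$.
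\end{enumerate}
Neither the two sets nor the bijection depend on $\omega$.
\end{theorem}

\begin{proof}
Take an object of either kind, and a metric $h$ given by Theorem \ref{th:main}. It
defines a good wild harmonic bundle. By Theorem \ref{th:moch}, the object of the other
kind has a good parabolic structure to which the $G$-metric $h$ is adapted. By Theorem
\ref{th:main} this object is polystable with $\ch_2=0$, and its isomorphism class does
not depend on $h$. The same $h$ can be used to go back, and it determines the original
parabolic structure. So the two maps are inverse to each other. Finally, the existence
of an adapted pluriharmonic metric does not involve $\omega$.
\end{proof}

\appendix
\section{Two matrix inequalities}

The first inequality is due to Henrici \cite{He}. The constant $c_r$ depends only on
the size $r$ of the matrices.

\begin{lemma}\label{lem:matrices}
\begin{enumerate}
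\item If $A$ has eigenvalues $\zeta_j$, then
$0\leq|A|^2-\sum|\zeta_j|^2\leq c_r\,|[A,A^\dagger]|$.
\item If $A,B,C$ are Hermitian, then
\[
|\tr(A[B,C])|\leq c_r\big(|[A,B]|+|[B,C]|+|[C,A]|\big)^{3/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Make $A$ upper triangular in a unitary basis. The middle expression is then
$\sum_{i<j}|A_{ij}|^2$, while
\[
\tr\big(\operatorname{diag}(1,\dots,r)[A^\dagger,A]\big)=\sum_{i<j}(j-i)|A_{ij}|^2 .
\]

(2) By homogeneity it is enough to bound the trace when the three commutators have norm
at most $1$. Diagonalize $A$, and group its eigenvalues $a_i$ into clusters by cutting
at each gap of size at least $1$. Write $A=A_0+A_1$, where $A_0$ is scalar on each
cluster and $A_1$ is bounded. The entries of $B$ and $C$ joining different clusters are
at most $|a_i-a_j|^{-1}\leq1$ in modulus. So both terms of
\[
\tr(A[B,C])=\tr(A_1[B,C])+\tr([A_0,B]\,C)
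\]
are bounded.
\end{proof}

\end{document}
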